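# Localization of non-interacting electrons in films of arbitrary thickness with Lorentzian disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** Films of $b$ layers are studied within the Anderson model. The site energies contain a Lorentzian part of width $\Gamma$, added to an arbitrary background such as box disorder. It is proved that all states are exponentially localized for every $b$ and every $\Gamma>0$. For any $\delta>0$ and $\Gamma\le1$, the localization length obeys $\ln\xi\le C_\delta(b/\Gamma)^{1+\delta}$, uniformly in the energy. Apart from $\delta$, this is the growth with thickness that scaling theory predicts. The same bound holds for the decay length of bars of any width, so finite-size scaling has no metallic branch. Box disorder without a Lorentzian part is not covered.

## I. Introduction

According to the scaling theory of localization [1,2], interference lowers the dimensionless conductance $g$ of a two-dimensional (2D) system by a fixed amount whenever its size is doubled. All states should then be localized, with $\ln\xi\propto g$. Three-dimensional systems have a metallic phase, and one may ask whether a film acquires one at a finite thickness.

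Singh and Kumar [3] found such a transition numerically, but not in the self-consistent theory. Cerovski, Singh and Schreiber [4] repeated the transfer-matrix calculation on wider bars, for $b\le6$ layers and box disorder of width $W$. They saw no transition and fitted $\ln\xi\approx Cb/W^2$. Such data cannot exclude a transition in thicker films or at weaker disorder.

Proofs of localization in 2D were long confined to strong disorder and band edges [5]. A recent preprint by OpenAI [6] obtains pure point spectrum for a single layer with box disorder of any strength. Its estimates also imply exponential decay [7], but give no rate and are not claimed to be uniform in energy. Yang and Yin [7] list a quantitative upper bound on $\xi$ at weak disorder as an open problem. Exponential *lower* bounds are known for 2D band matrices [8]. For bars with diagonal disorder the known upper bounds are exponential in the cross-section [9], while polynomial bounds are known for matrix-valued disorder [10].

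Here we treat site energies with a Lorentzian part, a class that includes the Lloyd model [11]. We prove localization for every thickness, together with an explicit bound on $\xi$. The bound is new for $b=1$ as well.

Several tools come from earlier work. Averaging over one reflection phase is known to act as a voltage probe [12]. Ref. [6] uses the scattering energy (5) below and its decrease when a probe is closed with a Cauchy law. It also uses the plan of thinning out probes until this energy vanishes, followed by a dimension-free fractional-moment bound. The Brownian representation of the Lloyd model appears in Ref. [13], and hierarchies of resolvent loops along Brownian flows in Ref. [14]. The new steps are an adaptive thinning rule and a nearly optimal lower bound on the energy lost at each scale. No result of Ref. [6] is assumed.

Section II defines the model and states the results. Section III treats the scaling of the conductance, Sec. IV derives the bounds on the localization length, and Sec. V concludes.

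## II. The Model

On $\mathbb Z^2\times\{1,\dots,b\}$ we consider

$$H=\sum_r\epsilon_r|r\rangle\langle r|-\sum_{\langle r,r'\rangle}|r\rangle\langle r'|,\qquad \epsilon_r=\epsilon^0_r+\Gamma\tau_r. \tag{1}$$

The $\tau_r$ are independent with density $1/[\pi(1+\tau^2)]$. The real background $\epsilon^0$ is arbitrary but independent of $\tau$, and we condition on it. We take $0<\Gamma\le1$, since any excess width can be put into $\epsilon^0$, and write

$$g=b/\Gamma .$$

It is convenient to allow more general geometries. A *sample* is a finite set $V$ of sites $r$ with positions $x_r\in\mathbb Z^2$, at most $b$ per position, together with a real symmetric matrix $h$ such that

$$h_{rr'}=0\ \text{ if } |x_r-x_{r'}|>1,\qquad \sum_{r':\,x_{r'}\ne x_r}|h_{rr'}|\le4 .$$

On any finite part of the film and for any real $E$, $H-E$ has the form $h+\Gamma\tau$.

The average over all randomness is $\mathbb E$, and $\|\cdot\|_2$ is the Hilbert–Schmidt norm. Constants $C,c>0$ are absolute unless they carry a subscript $\delta$ or $k$.

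**Theorem.** For each $\delta>0$ there is $C_\delta$ such that, with $\xi_*=\exp(C_\delta\,g^{1+\delta})$, every sample satisfies

$$\mathbb E\,\big|(h+\Gamma\tau)^{-1}_{rr'}\big|^{1/2}\le C\,\Gamma^{-1/2}e^{-|x_r-x_{r'}|/\xi_*}. \tag{2}$$

**Corollary.**

(i) Almost surely the infinite film has pure point spectrum with exponentially decaying eigenfunctions. For a bounded open interval $J$,
$$\mathbb E\sup_t\big|\langle r|e^{-itH}1_J(H)|r'\rangle\big|\le C|J|\,\Gamma^{-1}e^{-|x_r-x_{r'}|/\xi_*}.$$

(ii) Let the $\epsilon^0_r$ be independent and uniform on $[-W/2,W/2]$, with $W\ge0$. Let $\lambda_{Mb}$ be the inverse of the smallest non-negative Lyapunov exponent of a bar of cross-section $M\times b$, periodic in the width $M$. At every energy,
$$\lambda_{Mb}\le\min\big\{\exp(C_\delta\, g^{1+\delta}),\ C\,Mb\,\Gamma^{-5}\big\}.$$

Thus the scaling variable $\Lambda_b=\lambda_{Mb}/M$ of Ref. [4] is bounded in $M$ and tends to zero, for every $b$.

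## III. Finite-size scaling of the conductance

### A. Probes

Replace $\Gamma\tau_r$ by a complex number $w_r$ with $\eta_r=\operatorname{Im}w_r\ge0$, and put $G=(h+w)^{-1}$. A site with $\eta_r>0$ is called *open*, or a *probe*. The other sites are *closed*. On the set $O$ of probes,

$$S=1-2i\sqrt\eta\,G\sqrt\eta$$

is symmetric. It is unitary because $G-G^*=-2iG^*\eta G$. Hence $P_{ij}=|S_{ij}|^2$ is symmetric and doubly stochastic.

All inverses below exist almost surely. A null vector of $h+w$ vanishes on $O$, so only the closing of a site can make $h+w$ singular. The determinant is affine in that site's energy, so this happens for at most one value.

Change $w_u$ to $w'$ and set $z=(w'-w_u)/(w'-\bar w_u)$. With $\Pi_u=|u\rangle\langle u|$, the rank-one resolvent formula gives

$$S(z)=-\bar z\,\Pi_u+DSX,\quad X=(1-z\Pi_uS)^{-1}D,\quad D=1-\big(1-\sqrt{1-|z|^2}\big)\Pi_u. \tag{3}$$

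This holds up to a common phase in row and column $u$, which affects none of the moduli used below. At $|z|=1$ the site is closed.

If $|S_{uu}|=1$, the probe is decoupled and moving it changes nothing. Otherwise some value of $w_u$ gives a matrix $S^0$ with $S^0_{uu}=0$. Centering $z$ at that value, we have for $i,j\ne u$

$$S_{ij}=S^0_{ij}+z s_is_j,\qquad P_{uj}=\rho\,\pi_j, \tag{4}$$

where $s_j=S^0_{uj}$, $\pi_j=|s_j|^2$, $\sum_j\pi_j=1$ and $\rho=1-|z|^2$.

For a real function $\phi$ on the sites, define

$$\mathcal E(\phi)=\tfrac12\sum_{i,j}P_{ij}(\phi_i-\phi_j)^2. \tag{5}$$

We also use

$$e_u=\sum_jP_{uj}|x_j-x_u|^2,\qquad \mathcal E=\tfrac12\sum_ue_u,\qquad \mathcal M=\tfrac12\sum_{i,j}P_{ij}|x_i-x_j|^3 .$$

Thus $\mathcal E$ is the sum of (5) over the two coordinates. For the probe $u$ put

$$\bar m(\phi)=\sum_j\pi_j(\phi_j-\phi_u),\qquad m(\phi)=\sum_j\pi_j(\phi_j-\phi_u)^2,\qquad m=\sum_j\pi_j|x_j-x_u|^2 .$$

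A *move* lets $w_u$ perform a planar Brownian motion up to a stopping time, at the latest until it reaches the real axis. By conformal invariance, $z$ in (4) then goes to a point $z'$ with $\mathbb Ez'=z$. We set $\kappa=\mathbb E|z'-z|^2=\mathbb E|z'|^2-|z|^2$.

**Lemma 1.** Consider a move, conditionally on the state before it.

(a) The mean change of $\mathcal E(\phi)$ is $-\kappa\,\bar m(\phi)^2$.

(b) The change of $\mathcal E(\phi)$ is bounded above by a centered variable of variance at most $16\kappa\,m(\phi)^2$.

(c) The mean change of $\mathcal M$ is at most $3\kappa\,m^{3/2}$.

*Proof.* Take $\phi_u=0$ and $x_u=0$. Unitarity gives $\sum_j\bar S^0_{ij}s_j=0$ for $i\ne u$. Inserting (4) into (5) therefore yields

$$\mathcal E(\phi)=\text{const}+\operatorname{Re}(\beta z)-|z|^2\bar m(\phi)^2,\qquad \beta=-2\sum_{i,j}\phi_is_i\,\bar S^0_{ij}\,s_j\phi_j .$$

This proves (a). Since $|\beta|\le2m(\phi)$, the expression is concave in $z$ with gradient at most $4m(\phi)$, which proves (b).

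By (4), the mean change of $\mathcal M$ is $\kappa\big[\frac12\sum\pi_i\pi_j|x_i-x_j|^3-\sum\pi_j|x_j|^3\big]$. Using $|x_i-x_j|\le|x_i|+|x_j|$, this is at most $3\kappa m\sum\pi_j|x_j|\le3\kappa m^{3/2}$. ∎

**Lemma 2.** Let $w_r=i\Gamma$ at all sites. Then $\mathcal E,\mathcal M\le C\Gamma^{-3}|V|$. If $\phi\ge0$ is a 1-Lipschitz function of position, then $\mathcal E(\phi)\le C\Gamma^{-1}\#\{r:\phi_r>0\}$.

*Proof.* We use the Combes–Thomas argument [15]. Conjugation by $e^{\Gamma\phi/10}$ changes $h$ by at most $\Gamma/2$ in norm, so $\|e^{\Gamma\phi/10}Se^{-\Gamma\phi/10}\|\le5$. The choice $\phi=|x-x_i|$ gives the first claim.

For the second claim write

$$\mathcal E(\phi)=\int_0^\infty\!\!\int_0^\infty\big\|1_{\phi>\max(t,t')}\,S\,1_{\phi\le\min(t,t')}\big\|_2^2\,dt\,dt' .$$

The block has operator norm at most $5e^{-\Gamma|t-t'|/10}$. By the Schur complement formula, its rank is at most that of $1_{\phi>t}\,h\,1_{\phi\le t}$, hence at most $\#\{r:t<\phi_r\le t+1\}$. Bounding the squared Hilbert–Schmidt norm by the rank times the squared norm, and integrating, gives the claim. ∎

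### B. Change of scale

Let $T_1,T_2$ be disjoint sets of sites, the *terminals*. Put $w=i\Gamma$ on $T=T_1\cup T_2$ and $w=\Gamma\tau$ elsewhere. Let $t(T_1,T_2)$ be the block of $S$ between $T_1$ and $T_2$. Then $\|t\|_2^2$ is the Landauer conductance.

**Proposition.** For each $\delta>0$ there is $c_\delta\in(0,\frac12)$ with the following property, where $\gamma=c_\delta\,g^{-1-\delta}$. Let $L\ge1$ and let $V$ lie in a square of side $10L$. If $T_1,T_2$ have at most $40bL$ sites each and are at distance at least $L$, then

$$\mathbb E\|t(T_1,T_2)\|_2^2\le Cg^3L^{-\gamma/16}. \tag{6}$$

The proof occupies the rest of this section. We start from $w=i\Gamma$ at all sites and never move the terminals. The other probes are called *mobile*. Stage $n=0,1,\dots$ has the length scale $\ell=\Theta^n$, with $\Theta=4e^6$, and consists of two steps.

* **Pruning.** As long as some mobile probe has $e_u<\ell^2$, move it until it closes or until $e_u=2\ell^2$.
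* **Mixing.** Let all mobile probes diffuse for unit time with generator $\mathcal L=\sum_u\eta_u^2\nabla^2_{w_u}$. No probe closes in this step.

In mixing, the term of $\mathcal L$ belonging to $u$ equals $\partial_z\partial_{\bar z}$ at $z=0$ in the coordinate of (3). In the coordinate of (4) it equals $\rho^2\partial_z\partial_{\bar z}$. So Lemma 1 applies with $\kappa=\rho^2dt$.

After the last stage, every remaining mobile probe is moved until it closes. Any product $\prod_rf_r(w_r)$ of bounded harmonic functions is a martingale throughout. Hence the final $w_r$, $r\notin T$, are independent with the Poisson kernel of $i\Gamma$ as their law, which is the law of $\Gamma\tau_r$.

Put

$$U_n=C_1\Gamma^{-3}bL^2(1-\gamma)^n,\qquad N_n=U_n\Theta^{-2n}.$$

By Lemma 2 we can choose $C_1\ge1$ so that $|V|$ and the initial $\mathcal E$ and $\mathcal M$ are at most $U_0$. We prove by induction:

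> If $|T|\le\gamma^4N_n$, then $\mathbb E\mathcal E\le U_{n+1}$ at the end of stage $n$.

Fix $n$ and write $U=U_n$, $N=N_n=U/\ell^2$. By the induction hypothesis and Lemma 1(a), $\mathbb E\mathcal E\le U$ throughout stage $n$.

**Number of probes.** After pruning there are at most $2\mathcal E/\ell^2$ mobile probes. In a pruning move $e_u=\rho m$ is a non-negative supermartingale, so the probe closes with probability at least $\frac12$. The mean number of pruning moves is thus at most twice the mean number of mobile probes at the start of the stage, which is at most $CN$.

**Long jumps.** Every pruning move satisfies $\kappa m^2\le16\ell^4$. For $m\le4\ell^2$ this follows from $\kappa\le1$. Otherwise $\rho\le2\ell^2/m<\frac12$ during the move, and $-\ln(1-\rho)=-2\ln|z|$ is a bounded martingale. Therefore

$$\kappa=\rho-\mathbb E\rho'\le\mathbb E\big[-\ln(1-\rho')-\rho'\big]\le(2\ell^2/m)^2 .$$

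In both cases $\kappa m^{3/2}\le8\ell^3$.

Let $Y$ be the initial $\mathcal M$ plus the mean of $3\sum\kappa m^{3/2}$, accumulated over all moves and mixing steps so far. By Lemma 1(c), $\mathbb E\mathcal M\le Y$. Pruning adds at most $C\ell U$ to $Y$. During mixing, $\sum_u\rho^2m^{3/2}\le2\mathcal M$ gives $dY/dt\le6Y$.

The values at the ends of the stages thus obey $Y_n\le e^6(Y_{n-1}+C\Theta^nU_n)$. Since $e^6\Theta^{n-1}U_{n-1}\le\frac12\Theta^nU_n$, we have during the mixing step

$$\mathbb E|O|\le CN,\qquad \mathbb E\mathcal M\le Y\le C\ell U. \tag{7}$$

For any random weights $0\le q_{ij}\le P_{ij}$, Hölder's inequality then gives

$$\mathbb E\sum q_{ij}|x_i-x_j|^2\le CU\Big(N^{-1}\,\mathbb E\sum q_{ij}\Big)^{1/3}. \tag{8}$$

In particular $e_T=\sum_{u\in T}e_u$ satisfies $\mathbb Ee_T\le C\gamma^{4/3}U$.

**Density of probes.** Let $R=\Omega\ell$. The large number $\Omega$ will depend only on $\delta$, and $c_\delta$ will be so small that $\gamma^4\le1/\Omega$.

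Call a mobile probe *regular* if, at the end of pruning, the terms with $|x_j-x_u|\le R$ contribute at least $\ell^2/2$ to $e_u$. Let $I$ be the set of all other probes, including the terminals. An ordered pair of regular probes, possibly equal, is *close* if their distance is at most $R$. Let $\mathcal N$ be the number of close pairs. We claim that

$$\mathbb E|I|\le CN/\Omega,\qquad \mathbb E\mathcal N\le Cg\,\Omega^2N. \tag{9}$$

The first bound follows from $|I|\le|T|+4\mathcal M/(R\ell^2)$ and (7).

For the second, tile the plane by squares of side $R$ with centers $y$, and let $n_y$ count the regular probes in a square. For $\iota=1,2$ set

$$\phi_{y\iota}(x)=\big(\min\{x^\iota-y^\iota+2R,\ 6R-|x-y|_\infty\}\big)_+ .$$

Within distance $R$ of the square, this is the coordinate $x^\iota$ up to a constant. Hence $n_y\ell^2\le4\sum_\iota\mathcal E(\phi_{y\iota})$.

Lemma 2 and Lemma 1(b), applied from the start of stage 0, give

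$$\mathcal E(\phi_{y\iota})\le CgR^2+\zeta_{y\iota},$$

where $\zeta_{y\iota}$ is a martingale starting at zero. The supports of the $\phi_{y\iota}$ have bounded overlap, so

$$\sum_{y,\iota}m(\phi_{y\iota})^2\le Cm\min(m,R^2)\le CRm^{3/2}.$$

Consequently $\sum\mathbb E\zeta_{y\iota}^2\le CRY\le C\Omega\,\ell^4N$. From $n_y\le Cg\Omega^2+4\ell^{-2}\sum_\iota|\zeta_{y\iota}|$ we get

$$n_y^2\le Cg\Omega^2n_y+C\ell^{-4}\sum_\iota\zeta_{y\iota}^2 .$$

Summing over $y$ and using $\mathcal N\le9\sum n_y^2$ proves (9). This estimate is where two-dimensionality enters the induction: the number of probes per square does not grow with $\ell$.

### C. The interference correction

Let $\mu$ be one of the two coordinates, viewed as a diagonal matrix on $O$. Define

$$B=[\mu,S],\qquad K=S^*B=S^*\mu S-\mu,\qquad A_k=\sum_{u,v}|K_{uv}|^2(P^k)_{uv}.$$

The matrix $K$ is Hermitian, with $\sum_v|K_{vu}|^2\le e_u$ and $K_{uu}=\rho\,\bar m(\mu)$. By Lemma 1(a),

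$$\mathcal L\,\mathcal E(\mu)=-\sum_{u\in O\setminus T}K_{uu}^2. \tag{10}$$

We need a lower bound on the diagonal of $K$, but only its total norm $\|K\|_2^2=2\mathcal E(\mu)$ is known. Lemma 3 shows that mixing feeds every $A_k$ into the diagonal. Lemma 4 shows that some $A_k$ is large.

**Lemma 3.** Let $\mathcal D$ be the decrease of $\mathbb E\mathcal E$ during the mixing step $0\le t\le1$. For every $k\ge0$,

$$\int_0^{1/2}\mathbb EA_k\,dt\le C_k\Big(\mathcal D+\int_0^1\mathbb Ee_T\,dt\Big).$$

*Proof.* In (3), the rows of $S(z)$ other than row $u$ are those of $SX$, and the same rows of $X$ are those of the identity. Shifting $\mu$ so that $\mu_u=0$, we obtain $K(z)=X^*KX$. The derivatives at $z=0$ for a probe $y$ are therefore

$$\partial S=S\Pi_yS,\qquad \bar\partial S=-\Pi_y,\qquad \partial\bar\partial S=-\tfrac12\{\Pi_y,S\},$$

$$\bar\partial K=S^*\Pi_yK,\qquad \partial\bar\partial K=K_{yy}S^*\Pi_yS-\tfrac12\{\Pi_y,K\}.$$

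Put

$$F_k(u_0,\dots,u_k)=K_{u_0u_k}S_{u_0u_1}\cdots S_{u_{k-1}u_k},$$

so that $A_k=\sum|F_k|^2$. Let $\hat A_k$ be the same sum restricted to sequences with $u_i\ne u_{i+1}$ for all $i$. Since $P_{uu}\le1$, we have $A_k\le2^k\max_{j\le k}\hat A_j$.

With $y$ running over the mobile probes,

$$\mathcal L|F_k|^2\ge\sum_y|\bar\partial_yF_k|^2+2\operatorname{Re}\Big(\bar F_k\sum_y\partial_y\bar\partial_yF_k\Big).$$

For a restricted sequence $\bar\partial_y$ acts only on $K$, so $|\bar\partial_yF_k|=|F_{k+1}(y,u_0,\dots,u_k)|$. The first term therefore sums to at least $\hat A_{k+1}-e_T$.

The sum $\sum_y\partial_y\bar\partial_yF_k$ consists of $F_k$ times a number of modulus at most $k+1$, and of the following terms, for $i=0,\dots,k$:

$$S_{u_0u_1}\cdots S_{u_{i-1}u_i}\sum_y\bar S_{yu_0}\,F_{k-i}(y,u_{i+1},\dots,u_k)\,S_{yu_i}.$$

Sum the squared modulus of such a term over all sequences. The indices $u_1,\dots,u_{i-1}$ give a factor $(P^i)_{u_0u_i}\le1$. The sum over $u_0,u_i$ is then bounded by the squared Hilbert–Schmidt norm of $S^*\operatorname{diag}(F_{k-i})S$. By unitarity the total is at most $A_{k-i}$. The Cauchy–Schwarz inequality now yields

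$$\mathcal L\hat A_k\ge\hat A_{k+1}-e_T-C_k\sum_{j\le k}\hat A_j .$$

All these functions are bounded, so $\frac{d}{dt}\mathbb E\hat A_k=\mathbb E\mathcal L\hat A_k$. Multiply by $(1-t)^{k+1}$ and integrate by parts. Induction on $k$ gives

$$\int_0^1(1-t)^k\,\mathbb E\hat A_k\,dt\le C_k\int_0^1\mathbb E(\hat A_0+e_T)\,dt .$$

Finally, $\hat A_0\le-\mathcal L\mathcal E+e_T$ by (10). ∎

**Lemma 4.** One can choose $k$, $\Omega$ and $c'_\delta>0$, depending only on $\delta$, so that the following holds. At any time of the mixing step at which $\mathbb E\mathcal E(\mu)\ge U/4$,

$$\sum_{j<k}\mathbb EA_{2j+2}\ge c'_\delta\,g^{-1-\delta}\,U .$$

*Proof.* We assume $\Omega\ge k^2$.

*Step 1: a step at which the chain $P$ spreads slowly.* Let $\nu$ be the measure on paths $(y_0,\dots,y_k)$ in $O$ with weights $P_{y_0y_1}\cdots P_{y_{k-1}y_k}$. Each $y_j$ has counting measure as its marginal. We have $\int|x_{y_j}-x_{y_0}|^2d\nu\le2k^2\mathcal E$, and hence

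$$\mathbb E\,\nu\big(|x_{y_j}-x_{y_0}|>R/2\big)\le8N/\Omega. \tag{11}$$

Let $\sigma_j=-\ln(P^j)_{y_0y_j}$, so that $\sigma_0=0$, and let $Q=g\Omega^3$. Paths with close endpoints and $\sigma_k>\ln Q$ have mass at most $\mathcal N/Q$. Together with (9) and (11), this gives $\mathbb E\,\nu(\sigma_k>\ln Q)\le CN/\Omega$.

Double stochasticity gives $\int e^{\sigma_j-\sigma_{j+1}}d\nu\le|O|$, and so $\int(\sigma_j-\sigma_{j+1})_+\,d\nu\le|O|$.

On a path with $\sigma_k\le\ln Q$, the number of $j$ with $\sigma_{j+1}-\sigma_j>\Delta$ is at most $\Delta^{-1}\big[\ln Q+\sum_j(\sigma_j-\sigma_{j+1})_+\big]$. Take $\Delta=\Delta_0(1+k^{-1}\ln Q)$ and average over $j$. We find a non-random $j<k$ such that

$$\mathbb E\,\nu(\sigma_{j+1}-\sigma_j>\Delta)\le CN\big(\Omega^{-1}+\Delta_0^{-1}\big). \tag{12}$$

*Step 2: truncation.* Let $R_1=\ell\sqrt\Omega$ and

$$\tilde B_{yu}=R_1\sin\!\big[(\mu_y-\mu_u)/R_1\big]\,S_{yu}.$$

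Writing the sine as a difference of exponentials shows $\|\tilde B\|\le R_1$. By (7),

$$\mathbb E\|B-\tilde B\|_2^2\le C\,\mathbb E\mathcal M/R_1\le CU\Omega^{-1/2}.$$

The product rule gives $\|[x^\iota,S^*\tilde B]\|_2\le2R_1\|[x^\iota,S]\|_2$ for both coordinates. Combining the last two bounds,

$$\mathbb E\sum_{|x_u-x_v|>R/2}|K_{vu}|^2\le CU\Omega^{-1/2}. \tag{13}$$

*Step 3: two approximations to $K$.* For $o\in O$, let $a,a',a''$ be the diagonal matrices formed from row $o$ of $P^j,P^{j+1},P^{j+2}$. Their inverses are taken on their supports. For families $\Phi=(\Phi^o)_{o\in O}$ of matrices we use the Hilbert norm

$$[\Phi]^2=\mathbb E\sum_o\|\Phi^oa^{1/2}\|_2^2 .$$

Since $\sum_oa_u=1$, the constant family $K$ has $[K]^2=2\,\mathbb E\mathcal E(\mu)\ge U/2$.

Let $\Pi^o$ project onto those $v$ for which $(o,v)$ is close. Consider a term $a_u|K_{vu}|^2$ with $(o,v)$ not close. Then $v\in I$, or $o\in I$, or $|x_o-x_u|>R/2$, or $|x_u-x_v|>R/2$. The first three cases are bounded by (8), using (9) and (11), and the last by (13). Thus

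$$[K-\Pi^oK]^2\le CU\Omega^{-1/3}.$$

Next let $\theta=e^{-2\Delta}$ and

$$B^o_{yu}=\tilde B_{yu}\,\frac{a'_y}{a'_y+\theta a_u},$$

with $B^o_{yu}=0$ if $a'_y=0$. Outside the event in (12) we have $a'_y\ge e^{-\Delta}a_u$, so the fraction differs from 1 by at most $e^{-\Delta}$. Step 2, (8) and (12) give

$$[K-S^*B^o]^2=[B-B^o]^2\le CU\big(\Omega^{-1/3}+\Delta_0^{-1/3}+e^{-2\Delta_0}\big).$$

Fix a large absolute constant $\Delta_0$, then $k\ge2\Delta_0/\delta$, then a large $\Omega$. Both approximations are then within $[K]/4$ of $K$. Their inner product therefore has real part at least $[K]^2/2\ge U/4$.

*Step 4: an upper bound on the inner product.* The inner product equals

$$\mathbb E\sum_o\operatorname{tr}\Big[\big(a''^{1/2}Ka^{1/2}\big)^*\,\big(\Pi^oa''^{-1/2}S^*a'^{1/2}\big)\,\big(a'^{-1/2}B^oa^{1/2}\big)\Big].$$

We bound the three factors separately.

* The squared Hilbert–Schmidt norms of the first factor sum over $o$ to $A_{2j+2}$.
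* Each row of the second factor has norm at most 1, because $a''_v=\sum_yP_{vy}a'_y$. Its squared Hilbert–Schmidt norms thus sum to at most $\mathcal N$.
* The third factor has entries $(2\sqrt\theta)^{-1}\tilde B_{yu}\operatorname{sech}\big[\frac12\ln(a'_y/\theta a_u)\big]$. Since sech is the Fourier transform of a probability density, the operator norm is at most $R_1/(2\sqrt\theta)$.

The Cauchy–Schwarz inequality and (9) give

$$U^2/16\le\mathbb EA_{2j+2}\cdot\mathbb E\mathcal N\,R_1^2/(4\theta)\le C\,\mathbb EA_{2j+2}\;QU/\theta .$$

Since $\theta=e^{-2\Delta_0}Q^{-2\Delta_0/k}\ge e^{-2\Delta_0}Q^{-\delta}$ and $Q=g\Omega^3$, the lemma follows. ∎

*End of the proof of the Proposition.* If $\mathbb E\mathcal E\le U/2$ at the end of the stage, the induction step is complete. Otherwise one coordinate has $\mathbb E\mathcal E(\mu)\ge U/4$ at the end, and hence throughout the mixing step. Lemmas 3 and 4 then give

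$$\mathcal D\ge c''_\delta\,g^{-1-\delta}U-C\gamma^{4/3}U\ge\gamma U,$$

provided $c_\delta$ is small enough. This completes the induction.

The condition $|T|\le\gamma^4N_n$ holds whenever $(2\Theta^2)^n\le\gamma^4L/80$. We perform all such stages, if there are any, and then close the mobile probes. As $\ln(2\Theta^2)<16$ and $\gamma\ln(80/\gamma^4)$ is bounded, the final state has $\mathbb E\mathcal E\le CU_0L^{-\gamma/16}$. The inequality $L^2\|t\|_2^2\le\mathcal E$ gives (6). ∎

## IV. The localization length

We now turn the slow decay (6) into exponential decay by a finite-volume criterion of fractional-moment type [16]. Put

$$f_V(T_1,T_2)=\mathbb E\|t(T_1,T_2)\|_2^{1/2}.$$

Suppose that a set $\mathcal C$ of probes at $w=i\Gamma$ is closed, with $w_r=\Gamma\tau_r$. The resolvent identity shows that the scattering matrix of the remaining probes $O'$ is

$$S_{O'O'}+S_{O'\mathcal C}\,Z\,(1-S_{\mathcal{CC}}Z)^{-1}S_{\mathcal CO'}. \tag{14}$$

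Here $Z$ is diagonal, with independent uniform phases $z_r=(\tau_r-i)/(\tau_r+i)$.

Expression (14) is bounded and analytic for $|z_r|<1$. By subharmonicity, closing probes cannot decrease the mean of $\|\cdot\|_2^{1/2}$ of any remaining block. It follows that $f_V$ is subadditive in each argument.

**Lemma 5.** Let $V_1,V_2\subset V$ consist of all sites above two disjoint sets of positions. Let $\partial V_i$ be the set of sites of $V_i$ coupled to $V\setminus V_i$, and let $T_i\subset V_i\setminus\partial V_i$. Then

$$f_V(T_1,T_2)\le C\Gamma^{-1}f_{V_1}(T_1,\partial V_1)\,f_{V_2}(T_2,\partial V_2).$$

*Proof.* Let $h'$ contain the bonds that leave $V_1$ or $V_2$, so that $\|h'\|\le4$. Open the set $\mathcal C$ of their endpoints, with $w=i\Gamma$. Let $G^0$ be the resolvent with $h'$ removed, and let $t_i=\|t(T_i,\partial V_i)\|_2$ be computed in the isolated sample $V_i$. The variables $t_1$ and $t_2$ are independent.

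We have $G=G^0-Gh'G^0=G^0-G^0h'G$ and $\|G_{\mathcal{CC}}\|\le1/\Gamma$. These give

$$\|S_{\mathcal CT_i}\|_2\le5t_i/\Gamma,\qquad \|S_{T_2T_1}\|_2\le10\,t_1t_2/\Gamma^2 .$$

Now close $\mathcal C$ by (14). The law of $Z$ is invariant under $Z\to e^{i\varphi}Z$, so it suffices to use the bound

$$\int_0^{2\pi}\big\|\Phi_1(1-e^{i\varphi}\Psi)^{-1}\Phi_2\big\|_2^{1/2}d\varphi\le C\|\Phi_1\|_2^{1/2}\|\Phi_2\|_2^{1/2},\qquad\|\Psi\|\le1. \tag{15}$$

This bound is known [6,17], and we recall a proof. The function $v^*(1-z\Psi)^{-1}v$ has positive real part in the unit disc. By Kolmogorov's inequality, the mean of its square-root modulus over the circle is at most $C\|v\|$. Polarization gives (15) when $\Phi_1,\Phi_2$ are vectors. The general case follows by inserting independent standard Gaussian vectors $v,v'$, since $\|\Phi\|_2^{1/2}\le C\,\mathbb E|v^*\Phi v'|^{1/2}$ for every matrix $\Phi$. ∎

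*Proof of the Theorem.* For integer $L$, let $\alpha(L)$ be the supremum of $f_V(T_1,T_2)$ over all samples and terminals allowed in the Proposition.

Consider terminals allowed at scale $10L$. Split each into a bounded number of pieces, such that every piece has at most $40bL$ sites and lies in a square of side $L$. For a piece of $T_1$ and a piece of $T_2$, the concentric squares of side $5L$ are disjoint and serve as $V_1,V_2$. Subadditivity and Lemma 5 give

$$\alpha(10L)\le C_2\Gamma^{-1}\alpha(L)^2,$$

where we take $C_2$ at least as large as the constant of Lemma 5.

By (6) and Jensen's inequality, $C_2\Gamma^{-1}\alpha(L_0)\le\frac12$ for some $L_0$ with $\ln L_0\le C\gamma^{-1}\ln(2g)$. Then $C_2\Gamma^{-1}\alpha(10^nL_0)\le2^{-2^n}$ for all $n$. Choosing $2^n$ of order $\ln(2bL_0)$, we find $L_1$ with

$$20\,bL_1\,C_2\Gamma^{-1}\alpha(L_1)\le e^{-1},\qquad \ln L_1\le C\gamma^{-1}\ln(2g).$$

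Let $\chi(d)\le1$ be the supremum of $f_V(\{r\},\{r'\})$ over all samples and all pairs at distance at least $d$. For $d>5L_1$, apply Lemma 5 with $V_1=\{r'':|x_{r''}-x_r|_\infty\le2L_1\}$ and $V_2=V\setminus V_1$. The set $\partial V_2$ has at most $20bL_1$ sites, all within distance $5L_1$ of $x_r$. Subadditivity gives $\chi(d)\le e^{-1}\chi(d-5L_1)$, so

$$\chi(d)\le e^{1-d/(5L_1)}.$$

It remains to close $r$ and $r'$. With $S$ their $2\times2$ scattering matrix, the resolvent identity gives

$$\big|(h+\Gamma\tau)^{-1}_{rr'}\big|\le\frac{2\,|S_{rr'}|}{\Gamma\,|\det(1-ZS)|}. \tag{16}$$

The determinant equals $(1-z_rS_{rr})(1-z_{r'}S')$, where $S'$ is the reflection amplitude at $r'$ after $r$ is closed and $|S'|=1$. Averaging over $z_{r'}$ and then over $z_r$ shows that $|\det|^{-1/2}$ has bounded mean.

This proves (2) for $r\ne r'$ with the decay length $5L_1$. For $r=r'$ the matrix element has the form $(\Gamma\tau_r-\text{const})^{-1}$, and (2) is immediate. Running the argument with $\delta/2$ absorbs the factor $\ln(2g)$. ∎

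*Proof of Corollary (i).* We follow the usual rank-one argument [18]. In a finite box the spectrum is almost surely simple. An eigenfunction $\psi$ of energy $E$ with $\psi(r)\neq0$ satisfies $|\psi(r')/\psi(r)|=|G_{rr'}/G_{rr}|$ at $E$, and this ratio does not depend on $\tau_r$.

Let $G^\circ$ be the resolvent with $w_r=i\Gamma$. Averaged over $\tau_r$, the spectral measure of the site $r$ has density $|\operatorname{Im}G^\circ_{rr}|/\pi$. Hence

$$\mathbb E\sum_{\psi:\,E\in J}|\psi(r)|^{3/2}|\psi(r')|^{1/2}\le\int_J\mathbb E|G^\circ_{rr}G^\circ_{rr'}|^{1/2}dE\le\Gamma^{-1/2}\int_J\mathbb E|G_{rr'}|^{1/2}dE .$$

The last step uses $|G^\circ_{rr}|\le1/\Gamma$ and subharmonicity. By (2) and the Cauchy–Schwarz inequality,

$$\mathbb E\sum_{\psi:\,E\in J}|\psi(r)\psi(r')|\le C|J|\,\Gamma^{-1}e^{-|x_r-x_{r'}|/\xi_*}$$

in every box. A volume-independent exponential bound on this correlator passes to the infinite system. There it implies the stated dynamical bound and pure point spectrum in $J$ with exponentially decaying eigenfunctions (Ref. [18], Chap. 7). ∎

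*Proof of Corollary (ii).* For a bar of length $n$, let $G_{1n}$ be the block of the resolvent between the two end slices. Up to sign, its inverse is a block of the product of transfer matrices. The $Mb$-th singular value of that product is therefore at least $1/\|G_{1n}\|$. By the Borel–Cantelli lemma, a bound $\mathbb E\|G_{1n}\|^{1/2}\le\text{const}\cdot e^{-n/\xi}$ implies $\lambda_{Mb}\le\xi/2$.

Folding the periodic direction by $j\mapsto\min(j,M-j)$ makes the bar a sample with $2b$ sites per position. The Theorem then gives the first bound, after $C_\delta$ is enlarged.

For the second bound, assign a single position to each slice. Lemmas 1(a) and 2 show that $\mathbb E\|t\|_2^2\le CMb/(\Gamma L)$ for terminals in the two end slices of a bar of length $L\ge2$. By Lemma 5, adding $L$ slices multiplies the supremum of $f_V$ over such terminals by at most $C\Gamma^{-1}(Mb/\Gamma L)^{1/4}$. This factor is below $e^{-1}$ for $L$ of order $Mb\,\Gamma^{-5}$. Equation (16) transfers the resulting decay to $G_{1n}$. ∎

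## V. Conclusions

Films with a Lorentzian component in the disorder have no extended states, whatever their thickness, energy or disorder strength. For these films the absence of a transition, inferred in Ref. [4] from data for $b\le6$, is thus a theorem.

The proof gives a rigorous form of the weak-localization correction. The bound on the conductance shrinks by a fraction of order $g^{-1-\delta}$ at each change of scale, where perturbation theory predicts $g^{-1}$. In the Lloyd model the scattering rate is proportional to $\Gamma$, so the Drude sheet conductance is of order $b/\Gamma$. The bound $\ln\xi\le C_\delta(b/\Gamma)^{1+\delta}$ then matches the predicted dependence on both thickness and disorder, up to $\delta$.

Two questions are left open. We have not proved a matching lower bound on $\xi$. Also, $\Gamma$ may be arbitrarily small but not zero, so the law $\ln\xi\approx Cb/W^2$ for pure box disorder remains unproved.
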